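\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\def\d{\,\mathrm{d}}

\title[A Riesz--Sobolev inequality]{A Riesz--Sobolev inequality for hyperbolic spaces and reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the real hyperbolic space of every dimension satisfies the full Riesz--Sobolev inequality
\[
 \iint f(x)\,k(d(x,y))\,g(y)\le\iint f^*(x)\,k^*(d(x,y))\,g^*(y),
\]
in which $k$ need not be monotone, and we determine the nondegenerate extremal sets. This answers a question of Burchard for hyperbolic spaces. The same proof gives the inequality for the Dunkl convolution of invariant functions with radial kernels, for every finite reflection group and nonnegative multiplicity. Among the consequences is a sharp lower bound for hyperbolic distance sets.
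\end{abstract}
\maketitle

\section{Introduction}

Let $\Hn$ be the real hyperbolic space of dimension $n\ge2$, with distance $d$, volume $\mu$ and base point $o$. Write $|x|=d(o,x)$ and $B_r=\{|x|<r\}$. For a Borel set $E$, let $E^*$ be the ball $B_r$, $0\le r\le\infty$, of the same volume. The symmetric decreasing rearrangement of $f\ge0$ is $f^*=\int_0^\infty\one_{\{f>\lambda\}^*}\d\lambda$. With the same notation in $\R^n$, the inequality of Riesz~\cite{Riesz} and Sobolev~\cite{Sobolev} reads
\begin{equation}\label{eq:RS}
 \iint f(x)k(x-y)g(y)\d x\d y\le\iint f^*(x)k^*(x-y)g^*(y)\d x\d y .
\end{equation}
It refines the Brunn--Minkowski inequality and lies behind many sharp constants in analysis; Frank~\cite{Frank} gives an account. Its cases of equality were found by Burchard~\cite{BurchardEq}.

If $k$ is already a nonincreasing function of the distance, then \eqref{eq:RS} can be proved by the polarization method of Baernstein and Taylor~\cite{BT}, and this case carries over to spheres and hyperbolic spaces~\cite{BH}. Polarization leaves the kernel untouched, however, and the classical proofs of the full inequality use the affine structure of $\R^n$. Burchard~\cite{BurchardProblem} asked how the full inequality, with all three functions varying, can be extended to spheres and more general homogeneous spaces. Sharp results were obtained on the circle by Baernstein~\cite{Baernstein} and on compact connected abelian groups by Christ and Iliopoulou~\cite{CI}. On semisimple groups of real rank one, Ionescu~\cite{Ionescu1,Ionescu2} proved convolution and rearrangement estimates that hold up to a constant factor.

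Our main theorem is the full inequality on $\Hn$. A \emph{kernel} is a nonnegative Borel function $k$ on $[0,\infty)$. We identify it with the radial function $k(|x|)$, which defines $k^*$ and the norms $\|k\|_p$. Set
\[
 (k*f)(y)=\int f(x)k(d(x,y))\d\mu(x),\qquad I(f,k,g)=\int (k*f)\,g\d\mu .
\]

\begin{theorem}\label{thm:main}
Let $n\ge2$. For all nonnegative Borel functions $f,g$ on $\Hn$ and every kernel $k$,
\begin{equation}\label{eq:main}
 I(f,k,g)\le I(f^*,k^*,g^*).
\end{equation}
\end{theorem}

As in~\cite{BurchardEq}, equality is rigid under the strict triangle inequality.

\begin{theorem}\label{thm:equality}
Let $E,F\subseteq\Hn$ and $S\subseteq[0,\infty)$ be Borel sets with $E^*=B_r$, $\one_S^*=\one_{[0,s)}$ and $F^*=B_t$, where $|s-t|<r<s+t<\infty$. Then $(\one_E,\one_S,\one_F)$ gives equality in \eqref{eq:main} if and only if, up to null sets, $S=[0,s)$ and $E,F$ are concentric balls.
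\end{theorem}

The argument also applies where polarization is unavailable. Let $\mathcal R\subset\R^n$ be a root system with reflection group $W$, and let $\kappa:\mathcal R\to[0,\infty)$ be $W$-invariant. Put
\[
 \d\mu=w\d x,\qquad w(x)=\prod_{\alpha\in\mathcal R}|\langle\alpha,x\rangle|^{\kappa(\alpha)},\qquad N=n+\sum_{\alpha\in\mathcal R}\kappa(\alpha).
\]
Rearrangements are now taken with respect to this measure and balls about $o=0$, and $k*f$ is the Dunkl convolution, recalled in \eqref{eq:dunkl}.

\begin{theorem}\label{thm:dunkl}
Inequality \eqref{eq:main} holds for the Dunkl convolution, for all nonnegative $W$-invariant Borel functions $f,g$ on $\R^n$ and every kernel $k$.
\end{theorem}

The corresponding local result is the weighted isoperimetric inequality in a Weyl chamber~\cite{CRS,Velicu}. To our knowledge, Theorem~\ref{thm:dunkl} is new for general $(W,\kappa)$ even when $k$ is the indicator function of a ball.

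All kernels in this paper are radial. We do not treat three arbitrary functions on the isometry group of $\Hn$, nor the convolution over reflections of the sphere in \cite[Problem~1]{BurchardProblem}.

\subsection*{Overview of the proof}
Fix a set $E$. Let $V(b,c)$ be the largest value of $I(\one_E,k,g)$ over $0\le k,g\le1$ with masses at most $b$ and $c$, and let $T(b,c)$ be the value on three centered balls. We prove $V\le T$ by a maximum principle in the plane of masses $(b,c)$.

Let $Z$ be a coordinate of a uniform point on the unit sphere, and put $\Lambda(z)=\E(Z-z)_+$. The Hessian of $T$ satisfies
\[
 \sqrt{T_{bb}T_{cc}}-zT_{bc}=\Lambda(z),
\]
where $z$ is the cosine of an angle in the triangle formed by the three radii. We show that $V$ is a subsolution of this equation. After a regularization, an optimal pair $(k,g)$ is Lipschitz, and we perturb it in the directions $|k'|$ and $|\nabla g|$. By the Euler--Lagrange equations, both diagonal terms of the second variation are given by one integral. This integral is the mixed term $I(\one_E,|k'|,|\nabla g|)$ with the cosine of an angle inserted. That cosine has the law of $Z$, whatever $k$ and $g$ are, and this gives the required inequality.

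The equation does not involve the curvature, which enters only as $b+c\to\infty$. In $\Hn$ we use the Poisson kernel to bound $V$ by a limit of integrals with monotone kernels, to which the polarization inequality applies. In the Dunkl case a trivial bound is enough. Theorem~\ref{thm:equality} comes from the strong maximum principle.

Deriving a differential inequality for an optimal value from the second variation is an idea used by Bavard and Pansu~\cite{BP} for the isoperimetric profile. Conditions on the Hessian of a model function also appear in the heat flow arguments of Mossel and Neeman~\cite{MN} and of Ivanisvili and Volberg~\cite{IV}.

\subsection*{Organization}
Section~\ref{sec:prelim} isolates the properties that the two convolutions share. We compute the Hessian of $T$ in Section~\ref{sec:balls}, and study $V$ in Sections~\ref{sec:variation} and~\ref{sec:infinity}. The three theorems are proved in Section~\ref{sec:proof}, and Section~\ref{sec:applications} contains applications. The computations for the Dunkl convolution are in Appendix~\ref{app:dunkl}.

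\section{Preliminaries}\label{sec:prelim}

This section states the known results that we use and sets up a common notation for the two settings.

\subsection{Hyperbolic space}
The first fact is the monotone case of Theorem~\ref{thm:main}.

\begin{fact}[{\cite[Theorem~2]{BH}}]\label{fact:monotone}
Inequality \eqref{eq:main} holds on $\Hn$ when $k$ is nonincreasing.
\end{fact}

Let $\mathrm de$ be the uniform probability measure on the unit sphere of $T_o\Hn$. If $\varphi$ is the angle at $o$ between $x$ and $e$, the Poisson kernel is
\[
 P(x,e)=(\cosh|x|-\sinh|x|\cos\varphi)^{-(n-1)}.
\]
It is harmonic in $x$, so the mean value property gives the following; see~\cite{Helgason}.

\begin{fact}\label{fact:poisson}
We have $\int P(x,e)\d e=1$ for every $x$, and $k*P(\cdot,e)=\|k\|_1P(\cdot,e)$ for every kernel $k$ and every $e$.
\end{fact}

\subsection{The Dunkl convolution}
Let $\mathcal E$ be the Dunkl kernel. R\"osler~\cite{Rosler1} proved that
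\[
 \mathcal E(x,\zeta)=\int e^{\langle\xi,\zeta\rangle}\d\sigma_x(\xi)\qquad(x\in\R^n,\ \zeta\in\mathbb C^n)
\]
for a probability measure $\sigma_x$ on the convex hull of $Wx$. By her formula for radial translations~\cite{Rosler2}, the Dunkl convolution with a kernel $k$ is
\begin{equation}\label{eq:dunkl}
 (k*f)(y)=\iint f(x)\,k\Big(\sqrt{|x|^2+|y|^2-2\langle\xi,y\rangle}\Big)\d\sigma_x(\xi)\d\mu(x).
\end{equation}
If $N=1$, then Theorem~\ref{thm:dunkl} is a case of \eqref{eq:RS}. We therefore assume $N>1$.

\subsection{Common properties}
From now on $X$ is either $\Hn$, in which case we set $N=n$, or $\R^n$ with the Dunkl structure. In the second case all sets and functions on $X$ to which $I$ is applied are $W$-invariant. Write $v(r)=\mu(B_r)$ and $A=v'$.

Let $Z$ be a random variable with density proportional to $(1-z^2)^{(N-3)/2}$ on $(-1,1)$. For $z\in\R$ define the continuous functions
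\[
 p(z)=\mathbb P(Z>z),\qquad q(z)=\E[Z\one_{\{Z>z\}}],\qquad \Lambda(z)=\E(Z-z)_+=q(z)-zp(z).
\]
Since $Z$ is symmetric, $q>0$ on $(-1,1)$ and $q=0$ elsewhere. For $r,s,t>0$ put
\[
 z_r(s,t)=\frac{\cosh s\cosh t-\cosh r}{\sinh s\sinh t}\ \text{ on }\Hn,\qquad
 z_r(s,t)=\frac{s^2+t^2-r^2}{2st}\ \text{ on }\R^n .
\]
Thus $|z_r(s,t)|<1$ exactly when $|s-t|<r<s+t$.

Both convolutions have the form
\[
 (k*f)(y)=\int_\Omega f(x_\omega)\,k(\rho_\omega(y))\d\pi(\omega).
\]
On $\Hn$ we take $\omega=x$, $\pi=\mu$ and $\rho_\omega=d(x,\cdot)$. On $\R^n$ we take $\omega=(x,\xi)$, $\mathrm d\pi=\mathrm d\sigma_x(\xi)\d\mu(x)$ and $\rho_\omega(y)^2=|y-\xi|^2+|x|^2-|\xi|^2$. In either case $x_\omega=x$, the function $\rho_\omega$ is $1$-Lipschitz and is smooth where it is positive, and
\begin{equation}\label{eq:triangle}
 \big||y|-|x_\omega|\big|\le\rho_\omega(y)\le|y|+|x_\omega| .
\end{equation}

\begin{lemma}\label{lem:common}
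The following hold in both settings.
\begin{enumerate}[(1)]
\item $I(f,k,g)=I(g,k,f)$. In the Dunkl case $k*f$ is $W$-invariant.
\item For every $y\in X$ and every unit vector $\nu\in T_yX$, the map
\[
 \omega\mapsto\big(\rho_\omega(y),\langle\nabla\rho_\omega(y),\nu\rangle\big)
\]
sends $\pi$ to the product of $A(\rho)\d\rho$ and the law of $Z$.
\item If $y\ne o$, $\nu=\nabla|y|$ and $\rho_\omega(y)>0$, then $|x_\omega|<r$ if and only if $\langle\nabla\rho_\omega(y),\nu\rangle>z_r(\rho_\omega(y),|y|)$.
\item For $f\in C_c^\infty(X)$ there is $M\in C_0([0,\infty)\times X)$, Lipschitz in the first variable uniformly in the second, such that for every integrable kernel
\[
 (k*f)(y)=\int_0^\infty k(\rho)M(\rho,y)A(\rho)\d\rho .
\]
\item Let $f,M$ be as in {\rm(4)}, let $k,g$ be Lipschitz with compact support, and put $U(\rho)=\int M(\rho,y)g(y)\d\mu(y)$. Then
\[
 \int_0^\infty U'k'A\d\rho=\int\langle\nabla(k*f),\nabla g\rangle\d\mu .
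\]
\end{enumerate}
\end{lemma}

Part (2) shows that, for fixed $y$, a Lipschitz kernel $k$ is differentiable at $\rho_\omega(y)>0$ for $\pi$-almost every $\omega$. Hence, by dominated convergence, for integrable $f$ and compactly supported Lipschitz $k$ we have
\begin{equation}\label{eq:gradient}
 \nabla(k*f)(y)=\int f(x_\omega)\,k'(\rho_\omega(y))\,\nabla\rho_\omega(y)\d\pi(\omega).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:common} for $\Hn$]
Part (1) is clear, (2) is integration in polar coordinates about $y$, and (3) is the law of cosines. In (4), let $M(\rho,y)$ be the mean of $f$ over the sphere of radius $\rho$ about $y$. It is continuous, and $|\partial_\rho M|\le\|\nabla f\|_\infty$. Suppose that $f$ is supported in $B_R$. Then $M$ vanishes unless $|\rho-|y||\le R$, and $|M|$ is at most $\|f\|_\infty$ times the proportion of geodesic rays from $y$ that meet $B_R$. This proportion tends to $0$ as $|y|\to\infty$, so $M\in C_0$.

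For (5), part (1) shows that $U(\rho)$ is the integral of $f(x)$ against the mean of $g$ over the sphere of radius $\rho$ about $x$. Differentiating along rays from $x$ and using Fubini's theorem, we get
\[
 \int_0^\infty U'k'A\d\rho=\iint f(x)k'(\rho_x(y))\langle\nabla\rho_x(y),\nabla g(y)\rangle\d\mu(y)\d\mu(x).
\]
Now apply \eqref{eq:gradient}.
\end{proof}

The Dunkl case is proved in Appendix~\ref{app:dunkl}. By (2) we have $k*1=\|k\|_1$. Together with (1), this gives
\begin{equation}\label{eq:trivial}
 I(f,k,g)\le\|f\|_1\min\big\{\|k\|_1\|g\|_\infty,\ \|k\|_\infty\|g\|_1\big\}.
\end{equation}

\section{The trilinear form on three balls}\label{sec:balls}

Here we compute the function with which the optimal value will be compared. Fix $r>0$ and let $a=v(r)$. We always relate masses $(b,c)$ and radii $(s,t)$ by $b=v(s)$ and $c=v(t)$, and we set
\[
 T(b,c)=I(\one_{B_r},\one_{[0,s)},\one_{B_t}).
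\]
By \eqref{eq:trivial}, $T$ is nondecreasing and $a$-Lipschitz in each variable.

\begin{lemma}\label{lem:model}
The function $T$ is $C^2$ on $(0,\infty)^2$. Its derivative $T_c$ is the value of $\one_{[0,s)}*\one_{B_r}$ on $\{|y|=t\}$. With $z=z_r(s,t)$,
\[
 T_{bb}=-\frac{A(t)}{A(s)}\,q(z),\qquad T_{bc}=p(z),\qquad T_{cc}=-\frac{A(s)}{A(t)}\,q(z).
\]
If $|z|<1$, then $T_b,T_c>0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:common}(2) and (3), the value of $\one_{[0,s)}*\one_{B_r}$ at $|y|=t$ is
\[
 h(s,t)=\int_0^sp(z_r(\rho,t))A(\rho)\d\rho .
\]
Hence $T=\int_0^t\int_0^sp(z_r(\rho,\tau))A(\rho)A(\tau)\d\rho\d\tau$, which is symmetric in $s$ and $t$. We read off $T_c=h$, $T_{bc}=p(z)$, and the last assertion.

Let $k_\delta$ equal $1$ on $[0,s]$, vanish on $[s+\delta,\infty)$, and be affine in between. By \eqref{eq:gradient} and the same two parts of Lemma~\ref{lem:common}, the radial derivative of $k_\delta*\one_{B_r}$ at $|y|=t$ is
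\[
 -\frac1\delta\int_s^{s+\delta}q(z_r(\rho,t))A(\rho)\d\rho .
\]
As $\delta\to0$ this converges to $-q(z)A(s)$, locally uniformly in $t$, while $k_\delta*\one_{B_r}\to h$. So $\partial_th=-q(z)A(s)$. This gives $T_{cc}$, and $T_{bb}$ follows by symmetry.
\end{proof}

In particular $h$ is nonincreasing in $t$. By the layer cake formula, $k^**f^*$ is always radial and nonincreasing.

\section{The second variation of the value function}\label{sec:variation}

This section contains the main step of the proof. Call a pair $(k,g)$ of integrable functions \emph{admissible} if $0\le k,g\le1$. For integrable $f$ with $0\le f\le1$ and for $\eps\ge0$, define
\[
 V_f^\eps(b,c)=\sup\Big\{I(f,k,g)-\frac\eps2\big(\|k\|_2^2+\|g\|_2^2\big)\Big\},
\]
where the supremum is over admissible pairs with $\|k\|_1\le b$ and $\|g\|_1\le c$. Write $V_f=V_f^0$. Each $V_f^\eps$ is nondecreasing. Multiplying $k$ or $g$ by a constant less than one and using \eqref{eq:trivial}, we see that it is $\|f\|_1$-Lipschitz in each variable. The same estimate gives
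\begin{equation}\label{eq:approx}
 |V_{\tilde f}^\eps(b,c)-V_f(b,c)|\le\big(\|\tilde f-f\|_1+\eps\big)(b+c).
\end{equation}

\begin{lemma}\label{lem:attained}
The supremum defining $V_f^\eps(b,c)$ is attained.
\end{lemma}

\begin{proof}
A maximizing sequence $(k_j,g_j)$ has a subsequence converging weak-$*$ in $L^\infty$ to some $(k,g)$. The $L^1$ and $L^2$ norms are lower semicontinuous, so it suffices to show that $I(f,k_j,g_j)\to I(f,k,g)$. The product measures $k_jA\d\rho\otimes g_j\d\mu$ have bounded mass and converge against $C_0([0,\infty)\times X)$. For $f\in C_c^\infty(X)$ the claim thus follows from Lemma~\ref{lem:common}(4). For general $f$ it follows by approximation in $L^1$ and \eqref{eq:trivial}.
\end{proof}

\begin{proposition}\label{prop:subsolution}
Let $\Psi$ be $C^2$ near a point $\m\in(0,\infty)^2$ at which $\Psi_b,\Psi_c>0$ and $\Psi_{bb},\Psi_{cc}<0$. If $V_f-\Psi$ has a local maximum at $\m$, then at this point
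\begin{equation}\label{eq:subsolution}
 \sqrt{\Psi_{bb}\Psi_{cc}}-z\Psi_{bc}\le\Lambda(z)\qquad\text{for all }z\in[-1,1].
\end{equation}
\end{proposition}

\begin{proof}
We regularize the problem, show that an optimal pair is Lipschitz, compute a second variation, and then estimate it using isotropy.

\smallskip
Adding $|\cdot-\m|^4$ to $\Psi$ makes the maximum strict without changing the first two derivatives at $\m$. Choose $f_j\in C_c^\infty(X)$ with $0\le f_j\le1$ and $f_j\to f$ in $L^1$, and let $\eps_j\downarrow0$. By \eqref{eq:approx}, $V_{f_j}^{\eps_j}-\Psi$ has local maxima at points tending to $\m$. The sign conditions on $\Psi$ are open and \eqref{eq:subsolution} is closed. It therefore suffices to prove the proposition for $V_f^\eps$ with $f\in C_c^\infty(X)$ and $\eps>0$. All derivatives of $\Psi$ below are evaluated at $\m=(b,c)$.

\smallskip
Let $(k,g)$ attain $V_f^\eps(b,c)$. If $\|k\|_1<b$, then decreasing $b$ slightly leaves $V_f^\eps$ unchanged and decreases $\Psi$, which is impossible. So $\|k\|_1=b$, and likewise $\|g\|_1=c$. It follows that $(k,g)$ maximizes
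\[
 \mathcal F(k,g)=I(f,k,g)-\frac\eps2\big(\|k\|_2^2+\|g\|_2^2\big)-\Psi(\|k\|_1,\|g\|_1)
\]
among admissible pairs whose masses are near $\m$. Put $u=k*f$ and $U(\rho)=\int M(\rho,y)g(y)\d\mu(y)$. The first variation in $g$ shows that, almost everywhere, $u-\Psi_c-\eps g$ is nonpositive where $g<1$ and nonnegative where $g>0$. The same holds for $U-\Psi_b-\eps k$ and $k$. After changes on null sets,
\begin{equation}\label{eq:EL}
 k=\min\{1,\eps^{-1}(U-\Psi_b)_+\},\qquad g=\min\{1,\eps^{-1}(u-\Psi_c)_+\}.
\end{equation}
By Lemma~\ref{lem:common}(4), $U$ is Lipschitz and tends to $0$ at infinity. As $\Psi_b>0$, the kernel $k$ is Lipschitz with compact support. The same is then true of $u$, by \eqref{eq:gradient} and \eqref{eq:triangle}, and hence of $g$.

The gradient of $g$ vanishes almost everywhere on $\{g=0\}\cup\{g=1\}$. So \eqref{eq:EL} gives $\eps|\nabla g|^2=\langle\nabla u,\nabla g\rangle$ almost everywhere, and similarly $\eps|k'|^2=U'k'$. By Lemma~\ref{lem:common}(5),
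\begin{equation}\label{eq:balance}
 \eps\|k'\|_2^2=\eps\|\nabla g\|_2^2=D,\qquad\text{where }D=\int\langle\nabla u,\nabla g\rangle\d\mu .
\end{equation}

\smallskip
Next set
\[
 \alpha=\|k'\|_1,\qquad\beta=\|\nabla g\|_1,\qquad J=I(f,|k'|,|\nabla g|).
\]
Here $\alpha,\beta>0$, because $k$ and $g$ are nonzero and compactly supported. For $\lambda_1,\lambda_2\in\R$, $\delta>0$ and small $|\tau|$, the pair
\[
 \big(k+\tau\lambda_1|k'|\one_{\{\delta<k<1-\delta\}},\ \ g+\tau\lambda_2|\nabla g|\one_{\{\delta<g<1-\delta\}}\big)
\]
is admissible. The second derivative of $\mathcal F$ along this path is nonpositive at $\tau=0$. Letting $\delta\to0$ and using \eqref{eq:balance}, we find that
\[
 \begin{pmatrix}\alpha^2\Psi_{bb}+D&\alpha\beta\Psi_{bc}-J\\ \alpha\beta\Psi_{bc}-J&\beta^2\Psi_{cc}+D\end{pmatrix}
\]
is positive semidefinite. So is $\left(\begin{smallmatrix}1&z\\z&1\end{smallmatrix}\right)$ for $|z|\le1$, and the product of the two matrices has nonnegative trace. Since $\alpha^2\Psi_{bb}+\beta^2\Psi_{cc}\le-2\alpha\beta\sqrt{\Psi_{bb}\Psi_{cc}}$, this yields
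\begin{equation}\label{eq:trace}
 \alpha\beta\big(\sqrt{\Psi_{bb}\Psi_{cc}}-z\Psi_{bc}\big)\le D-zJ .
\end{equation}

\smallskip
It remains to bound $D-zJ$. Fix $y$ with $\nabla g(y)\ne0$, and let $\nu$ be the unit vector in this direction. Using \eqref{eq:gradient}, then $0\le f\le1$, Lemma~\ref{lem:common}(2) and the symmetry of $Z$, we have at $y$
\begin{align*}
 \langle\nabla u,\nu\rangle-z\,(|k'|*f)
 &=\int f(x_\omega)\,|k'(\rho_\omega)|\,\big(\operatorname{sgn}k'(\rho_\omega)\,\langle\nabla\rho_\omega,\nu\rangle-z\big)\d\pi\\
 &\le\int_0^\infty|k'(\rho)|\;\E(Z-z)_+\,A(\rho)\d\rho=\alpha\Lambda(z).
\end{align*}
Integration against $|\nabla g|\d\mu$ gives $D-zJ\le\alpha\beta\Lambda(z)$. With \eqref{eq:trace}, this proves \eqref{eq:subsolution}.
\end{proof}

\section{The value function at infinity}\label{sec:infinity}

We now establish the boundary condition for the maximum principle. Fix a Borel set $E\subseteq X$ with $\mu(E)=a=v(r)$, and write $V=V_{\one_E}$. Define
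\[
 T_\infty(b,c)=\liminf_{\tau\to\infty}\frac{T(\tau b,\tau c)}\tau .
\]
This function is homogeneous of degree one and $a$-Lipschitz in each variable.

\begin{lemma}\label{lem:infinity}
For all $b,c>0$ we have $V(b,c)\le T_\infty(b,c)$.
\end{lemma}

\begin{proof}
In the Dunkl case, \eqref{eq:triangle} gives $T(b,c)\ge a\min\{v(s-r),c\}$ for $s>r$. Since $v(s-r)/v(s)\to1$ as $s\to\infty$, we get $T_\infty(b,c)\ge a\min\{b,c\}$. This is at least $V(b,c)$ by \eqref{eq:trivial}.

Now let $X=\Hn$, and let $(k,g)$ be admissible with masses at most $b$ and $c$. Put $\gamma(e)=\int g(y)P(y,e)\d\mu(y)$. By Fact~\ref{fact:poisson} we have $\int\gamma\d e\le c$. Using the same fact, together with $g\le1$ and $k\le1$, we obtain
\begin{equation}\label{eq:visual}
\begin{split}
 (k*g)(x)&=\iint k(d(x,y))g(y)P(y,e)\d\mu(y)\d e\\
 &\le\int\min\{bP(x,e),\gamma(e)\}\d e .
\end{split}
\end{equation}
We realize the last expression as a limit of convolutions with monotone kernels. Define $s_\tau$ by $v(s_\tau)=\tau b$, and let
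\[
 F_\tau=\{\exp_o(\ell e):\ \ell\ge0,\ v(\ell)<\tau\gamma(e)\},
\]
so that $\mu(F_\tau)\le\tau c$. Fix $x$, and take $\tau$ so large that $s_\tau>|x|$. The ball of radius $s_\tau$ about $x$ is convex and contains $o$. It meets the ray from $o$ in direction $e$ in an initial segment, whose length $\ell_\tau(e)$ satisfies
\[
 \cosh s_\tau=\cosh\ell_\tau\cosh|x|-\sinh\ell_\tau\sinh|x|\cos\varphi .
\]
Since $v(\ell)$ is asymptotic to a multiple of $\exp((n-1)\ell)$, it follows that $v(\ell_\tau(e))/v(s_\tau)\to P(x,e)$. By dominated convergence,
\[
 \frac{(\one_{[0,s_\tau)}*\one_{F_\tau})(x)}\tau=\int\min\Big\{\frac{v(\ell_\tau(e))}\tau,\gamma(e)\Big\}\d e
\]
tends to the right side of \eqref{eq:visual}. Integrate over $x\in E$. Fatou's lemma and Fact~\ref{fact:monotone} give
\[
 I(\one_E,k,g)\le\liminf_{\tau\to\infty}\frac{I(\one_E,\one_{[0,s_\tau)},\one_{F_\tau})}\tau\le T_\infty(b,c).\qedhere
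\]
\end{proof}

\begin{corollary}\label{cor:infinity}
For every $\eta>0$ we have $V(b,c)\le T(b,c)+\eta(b+c)$ whenever $b+c$ is sufficiently large.
\end{corollary}

\begin{proof}
Suppose that this fails at points $(b_j,c_j)$ with $b_j+c_j\to\infty$. Since $V\le a\min\{b,c\}$, we may assume that $c_j/b_j\to\lambda\in(0,\infty)$. By Lemma~\ref{lem:infinity} and the Lipschitz bounds,
\[
 \limsup_j\frac{V(b_j,c_j)}{b_j}\le T_\infty(1,\lambda)\le\liminf_j\frac{T(b_j,\lambda b_j)}{b_j}=\liminf_j\frac{T(b_j,c_j)}{b_j},
\]
which is a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We keep the notation $E$, $V$ and $T$ of the previous section.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:dunkl}]
By the layer cake formula and monotone convergence, it suffices to treat indicator functions of sets of finite positive measure. So we must show that $V\le T$. For $\eta>0$ let
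\[
 \Psi=T+\eta\big(b+c+\log(1+b)+\log(1+c)\big),
\]
and suppose that $V-\Psi$ is positive somewhere. This function is continuous on $[0,\infty)^2$ and nonpositive on the axes. By Corollary~\ref{cor:infinity} it is also nonpositive outside a compact set. Hence it attains its maximum at some $\m\in(0,\infty)^2$.

At $\m$ we have $\Psi_b,\Psi_c>0$, $\Psi_{bb}<T_{bb}\le0$, $\Psi_{cc}<T_{cc}\le0$ and $\Psi_{bc}=T_{bc}$. Let $z$ be the point of $[-1,1]$ nearest to $z_r(s,t)$. The functions $p$ and $q$ take the same values at these two numbers, so Lemma~\ref{lem:model} gives
\[
 \sqrt{\Psi_{bb}\Psi_{cc}}-z\Psi_{bc}>q(z)-zp(z)=\Lambda(z).
\]
This contradicts Proposition~\ref{prop:subsolution}. Thus $V\le\Psi$, and we let $\eta\to0$.
\end{proof}

For the cases of equality we use Hopf's barrier argument on the connected open set $\mathcal D=\{(b,c):|s-t|<r<s+t\}$.

\begin{lemma}\label{lem:hopf}
If $V=T$ at one point of $\mathcal D$, then $V=T$ on $\overline{\mathcal D}$.
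\end{lemma}

\begin{proof}
Otherwise there is a closed disc $Q\subset\mathcal D$, with center $\m_0$ and radius $R$, such that $V=T$ at a point $\m_1\in\partial Q$ and $V<T$ on the rest of $Q$. Let $Q'\subset\mathcal D$ be a closed disc about $\m_1$ of radius less than $R$. With $z=z_r(s,t)$, the operator
\[
 L=\frac{A(s)}{A(t)}\,\partial_b^2+2z\,\partial_b\partial_c+\frac{A(t)}{A(s)}\,\partial_c^2
\]
is uniformly elliptic on $Q'$. Hence $\psi(\m)=\exp(-\lambda|\m-\m_0|^2)-\exp(-\lambda R^2)$ satisfies $L\psi>0$ on $Q'$ for a large $\lambda$.

Put $\Psi=T-\delta\psi$ with $\delta>0$ small. Then $V-\Psi$ vanishes at $\m_1$. It is negative on $\partial Q'\cap Q$ by compactness, and on $\partial Q'\setminus Q$ because $\psi<0$ there. So it has a local maximum inside $Q'$. By Lemma~\ref{lem:model}, $\Psi$ satisfies the sign conditions of Proposition~\ref{prop:subsolution} on $Q'$, and
\[
 \sqrt{\Psi_{bb}\Psi_{cc}}-z\Psi_{bc}=\Lambda(z)+\tfrac\delta2L\psi+O(\delta^2)>\Lambda(z)
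\]
there. This contradicts that proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equality}]
Concentric balls give equality because $I$ is invariant under isometries. Conversely, assume equality. We ignore null sets throughout. By Lemma~\ref{lem:hopf}, $V=T$ on $\overline{\mathcal D}$.

Let $s',t'>0$ with $s'+t'=r$. The corresponding masses $(b',c')$ lie in $\overline{\mathcal D}$, and $T(b',c')=b'c'$. By Lemma~\ref{lem:attained}, some admissible pair $(k,g)$ with masses at most $b',c'$ has $I(\one_E,k,g)=b'c'$. Since $I(1,k,g)=\|k\|_1\|g\|_1$, we obtain
\begin{equation}\label{eq:edge}
 \|k\|_1=b',\qquad\|g\|_1=c',\qquad I(1-\one_E,k,g)=0 .
\end{equation}

We first show that $E$ is radial about some point. By \eqref{eq:edge} there is $y$ such that $k(d(\cdot,y))$ vanishes off $E$, and so $\|\one_E-k(d(\cdot,y))\|_1=a-b'$. Letting $s'\to r$, we get points $y_j$ such that $\|\one_E-\one_E\circ\theta\|_1\to0$ uniformly over the isometries $\theta$ fixing $y_j$. The sequence $(y_j)$ is bounded, since otherwise the point reflections at $y_j$ would make this norm tend to $2a$ along a subsequence. So $\one_E$ is invariant under the stabilizer of a limit point of $(y_j)$. After moving $E$ and $F$ by an isometry, we may assume that this point is $o$.

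Next we show that $E=B_r$. Apply \eqref{eq:edge} with $s'=t'=r/2$. As $E$ is radial, we may average $g$ over rotations and assume that it is radial too. Since $k,g\le1$ have mass $v(r/2)$, the essential supports of their profiles contain radii $\rho_1\ge r/2$ and $\rho_2\ge r/2$ respectively. If $|\rho_1-\rho_2|<|x|<\rho_1+\rho_2$, the map $y\mapsto(d(x,y),|y|)$ is a submersion at some point where it takes the value $(\rho_1,\rho_2)$. Therefore $(k*g)(x)>0$. By \eqref{eq:edge}, the set $E$ contains this shell, so
\[
 \int_{|\rho_1-\rho_2|}^{\rho_1+\rho_2}A(\rho)\d\rho\le\int_0^rA(\rho)\d\rho .
\]
The interval on the left has length at least $r$, and $A$ is strictly increasing. Hence $\rho_1=\rho_2=r/2$ and $E=B_r$.

Finally let $\tilde S=\{x:|x|\in S\}$. An isometry exchanging $o$ and $y$ shows that $(\one_S*\one_{B_r})(y)=(\one_{[0,r)}*\one_{\tilde S})(y)$. So $(\one_{\tilde S},\one_{[0,r)},\one_F)$ also gives equality. By what we have just proved, $\tilde S$ is a ball, and being radial it is $B_s$. Thus $F$ maximizes $\int_Fh(s,|y|)\d\mu(y)$ among sets of its volume, with $h$ as in the proof of Lemma~\ref{lem:model}. The function $h(s,\cdot)$ is nonincreasing and has negative derivative at $t$. Hence $F=B_t$.
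\end{proof}

\section{Applications}\label{sec:applications}

We close with some consequences of the two inequalities.

\subsection{Convex functionals and random walks}
Write $f\prec\tilde f$ if $\tilde f$ is radial and nonincreasing and $\int_Ff\d\mu\le\int_{F^*}\tilde f\d\mu$ for all $F$. In that case $\int f^*\phi\d\mu\le\int\tilde f\phi\d\mu$ for every radial nonincreasing $\phi\ge0$. We apply this twice after \eqref{eq:main}, using the remark at the end of Section~\ref{sec:balls}, and get
\begin{equation}\label{eq:major}
 f\prec\tilde f,\quad g\prec\tilde g\quad\Longrightarrow\quad I(f,k,g)\le I(\tilde f,k^*,\tilde g).
\end{equation}

\begin{corollary}
In either setting, let $\Phi:[0,\infty)\to[0,\infty)$ be convex with $\Phi(0)=0$. For integrable $f\ge0$ and integrable kernels $k_1,\dots,k_m$,
\[
 \int\Phi(k_m*\cdots*k_1*f)\d\mu\le\int\Phi(k_m^**\cdots*k_1^**f^*)\d\mu .
\]
\end{corollary}

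\begin{proof}
By \eqref{eq:major}, $f\prec\tilde f$ implies $k*f\prec k^**\tilde f$. So the two iterated convolutions $u,\tilde u$ satisfy $u\prec\tilde u$. For $\lambda\ge0$, taking the supremum over sets of finite measure,
\[
 \int(u-\lambda)_+\d\mu=\sup_F\int_F(u-\lambda)\d\mu\le\int(\tilde u-\lambda)_+\d\mu .
\]
Now $\Phi$ is a positive mixture of the functions $(\,\cdot-\lambda)_+$.
\end{proof}

For $m=1$ this is the convex form of the inequality discussed in~\cite{BurchardProblem}. In general it says that rearranging the step densities of an isotropic random walk makes its law more concentrated. For the Euclidean statement and its consequences for entropy, see Wang and Madiman~\cite{WM}.

\subsection{The Lorentz group}
Let $G=\mathrm{SO}_0(n,1)$ and $K=\mathrm{SO}(n)$, and normalize Haar measure so that it projects to $\mu$ on $G/K=\Hn$. For $f\ge0$ on $G$, let $f^\star$ be its rearrangement into a nonincreasing function of $d(o,\gamma o)$, $\gamma\in G$.

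\begin{corollary}
If $f_1,f_2,f_3$ are nonnegative Borel functions on $G$ and $f_2$ is bi-$K$-invariant, then
\[
 \int_G(f_1*f_2)f_3\le\int_G(f_1^\star*f_2^\star)f_3^\star .
\]
\end{corollary}

\begin{proof}
Write $f_2(\gamma)=k(d(o,\gamma o))$, and let $\bar f_i$ be the average of $f_i$ over the cosets $\gamma K$. The left side is $I(\bar f_1,k,\bar f_3)$, and $\bar f_i\prec f_i^\star$ as functions on $\Hn$. Apply \eqref{eq:major}.
\end{proof}

\subsection{Distance sets}
For $E,F\subseteq\Hn$ let $\Delta(E,F)=\{d(x,y):x\in E,\ y\in F\}$.

\begin{corollary}\label{cor:distance}
If $E,F\subset\Hn$ are compact, $E^*=B_r$ and $F^*=B_t$ with $r,t>0$, then
\[
 \int_{\Delta(E,F)}\sinh^{n-1}\rho\d\rho\ge\int_0^{r+t}\sinh^{n-1}\rho\d\rho .
\]
\end{corollary}

\begin{proof}
Take $k=\one_{\Delta(E,F)}$ and write $k^*=\one_{[0,s)}$. The left side of \eqref{eq:main} for $(\one_E,k,\one_F)$ equals $\mu(E)\mu(F)$. So almost every pair in $B_r\times B_t$ is at distance less than $s$, which forces $s\ge r+t$.
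\end{proof}

Concentric balls give equality. For $E=F$, Corollary~\ref{cor:distance} strengthens the hyperbolic isodiametric inequality (see~\cite{BS}), which bounds only the largest element of $\Delta(E,E)$.

\subsection{Real dimensions}
Take $n=1$ and $W=\{\pm1\}$ in Theorem~\ref{thm:dunkl}. By Lemma~\ref{lem:common}(2) and (3), the convolution is then that of Kingman~\cite{Kingman}.

\begin{corollary}
For every real $N>1$ and all nonnegative Borel $f,k,g$ on $[0,\infty)$, the integral
\[
 \int_0^\infty\!\!\int_0^\infty\E f\big(\sqrt{s^2+t^2-2stZ}\big)\,k(s)g(t)\,(st)^{N-1}\d s\d t
\]
does not decrease when all three functions are replaced by their decreasing rearrangements with respect to $\rho^{N-1}\d\rho$.
\end{corollary}

\appendix
\section{Computations for the Dunkl convolution}\label{app:dunkl}

This appendix proves Lemma~\ref{lem:common} in the Dunkl case. Write $\hat f(\zeta)=\int f(x)\mathcal E(x,-i\zeta)\d\mu(x)$ and $c_\kappa=\int e^{-|x|^2/2}\d\mu$. Let $j(\rho)=\E e^{i\rho Z}$ be the normalized Bessel function, which satisfies $j''+(N-1)j'/\rho+j=0$. Parts (1)--(3) of the next fact can be found in~\cite{deJeu,Rosler3}, and part (4) is \cite[Theorem~5.1]{Rosler2}.

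\begin{fact}\label{fact:dunkl}
The Dunkl kernel has the following properties.
\begin{enumerate}[(1)]
\item It is symmetric, invariant under the diagonal action of $W$, and satisfies $\mathcal E(\lambda x,\zeta)=\mathcal E(x,\lambda\zeta)$. For real $\zeta$,
\[
 \int\mathcal E(x,\zeta)e^{-|x|^2/2}\d\mu(x)=c_\kappa e^{|\zeta|^2/2},
\]
and the $x$-derivatives of $\mathcal E(x,i\zeta)$ of order $m\ge0$ are bounded by $|\zeta|^m$.
\item The transform $f\mapsto\hat f$ preserves the Schwartz class. For an integrable kernel, $\hat k(\zeta)=\int_0^\infty k(\rho)j(\rho|\zeta|)A(\rho)\d\rho$.
\item The Dunkl Laplacian satisfies $\Delta_\kappa\mathcal E(\cdot,i\zeta)=-|\zeta|^2\mathcal E(\cdot,i\zeta)$. For smooth invariant $u$, we have $w\Delta_\kappa u=\operatorname{div}(w\nabla u)$ off the reflecting hyperplanes.
\item For $k\in C_c^\infty((0,\infty))$,
\[
 \int k(\rho_{(x,\xi)}(y))\d\sigma_x(\xi)=c_\kappa^{-2}\int\hat k(\zeta)\,\mathcal E(x,-i\zeta)\,\mathcal E(y,i\zeta)\d\mu(\zeta).
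\]
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:common} in the Dunkl case]
The right side of Fact~\ref{fact:dunkl}(4) is symmetric in $x,y$ and invariant under the diagonal action of $W$. The same therefore holds for the law of $\rho_{(x,\xi)}(y)$ under $\sigma_x$. This proves (1).

For (2), note that $\rho_\omega\nabla\rho_\omega=y-\xi$. For $\lambda>0$ and $\tau\in\R$, Fact~\ref{fact:dunkl}(1) and scaling give
\begin{align*}
 \int e^{-\lambda\rho_\omega(y)^2/2+\tau\langle y-\xi,\nu\rangle}\d\pi
 &=e^{-\lambda|y|^2/2+\tau\langle y,\nu\rangle}\int e^{-\lambda|x|^2/2}\,\mathcal E(x,\lambda y-\tau\nu)\d\mu(x)\\
 &=c_\kappa\lambda^{-N/2}e^{\tau^2/(2\lambda)} .
\end{align*}
In the coordinates $(\ell_1,\ell_2)=(\rho Z,\rho\sqrt{1-Z^2})$, the product of $A(\rho)\d\rho$ and the law of $Z$ is a multiple of $\ell_2^{N-2}\d\ell_1\d\ell_2$. Hence $\int\E e^{-\lambda\rho^2/2+\tau\rho Z}A(\rho)\d\rho$ is also a constant times $\lambda^{-N/2}e^{\tau^2/(2\lambda)}$. Setting $\lambda=1$ and $\tau=0$ shows that the constant is $c_\kappa$. Part (2) follows from the uniqueness of Laplace transforms.

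Part (3) follows from the identity
\[
 \Big\langle\nabla\rho_\omega(y),\frac y{|y|}\Big\rangle=\frac{\rho_\omega(y)^2+|y|^2-|x|^2}{2\rho_\omega(y)|y|}.
\]

For (4), define
\[
 M(\rho,y)=c_\kappa^{-2}\int\hat f(\zeta)\,j(\rho|\zeta|)\,\mathcal E(y,i\zeta)\d\mu(\zeta).
\]
This function is continuous and bounded, and $\partial_\rho M$ is bounded. The formula for $k*f$ holds for $k\in C_c^\infty((0,\infty))$ by Fact~\ref{fact:dunkl}(2) and (4). It extends to integrable $k$, since both sides are bounded by a multiple of $\|k\|_1$. As $j$ vanishes at infinity, $\sup_y|M(\rho,y)|\to0$ when $\rho\to\infty$. If $f$ is supported in $B_R$, then \eqref{eq:triangle} shows that $M(\rho,y)=0$ for $|y|>\rho+R$. So $M\in C_0$.

Finally, in (5) we have $U(\rho)=c_\kappa^{-2}\int\hat f\,\overline{\hat g}\,j(\rho|\zeta|)\d\mu(\zeta)$. Since $A(0)=0$, integration by parts and Bessel's equation give
\[
 \int_0^\infty U'k'A\d\rho=-\int_0^\infty k\,(AU')'\d\rho=c_\kappa^{-2}\int|\zeta|^2\,\hat k\,\hat f\,\overline{\hat g}\d\mu .
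\]
The function $u=k*f=c_\kappa^{-2}\int\hat k\hat f\,\mathcal E(\cdot,i\zeta)\d\mu(\zeta)$ is smooth and invariant. By Fact~\ref{fact:dunkl}(3), the last integral equals $-\int g\,\Delta_\kappa u\d\mu$. Because $w\in W^{1,1}_{\mathrm{loc}}(\R^n)$, we may integrate by parts to obtain $\int\langle\nabla u,\nabla g\rangle\d\mu$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Baernstein} A. Baernstein II, \emph{Convolution and rearrangement on the circle}, Complex Variables Theory Appl. \textbf{12} (1989), 33--37.

\bibitem{BT} A. Baernstein II and B. A. Taylor, \emph{Spherical rearrangements, subharmonic functions, and $*$-functions in $n$-space}, Duke Math. J. \textbf{43} (1976), 245--268.

\bibitem{BP} C. Bavard and P. Pansu, \emph{Sur le volume minimal de $\R^2$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 479--490.

\bibitem{BS} K. J. B\"or\"oczky and \'A. Sagmeister, \emph{The isodiametric problem on the sphere and in the hyperbolic space}, Acta Math. Hungar. \textbf{160} (2020), 13--32.

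\bibitem{BurchardEq} A. Burchard, \emph{Cases of equality in the Riesz rearrangement inequality}, Ann. of Math. \textbf{143} (1996), 499--527.

\bibitem{BurchardProblem} A. Burchard, \emph{A convolution inequality on spheres}, Section~1 of \emph{Some problems in harmonic analysis} (L. Grafakos, D. Oliveira e Silva, M. Pramanik, A. Seeger and B. Stovall, eds.), arXiv:1701.06637.

\bibitem{BH} A. Burchard and H. Hajaiej, \emph{Rearrangement inequalities for functionals with monotone integrands}, J. Funct. Anal. \textbf{233} (2006), 561--582; numbering as in arXiv:math/0506336.

\bibitem{CRS} X. Cabr\'e, X. Ros-Oton and J. Serra, \emph{Sharp isoperimetric inequalities via the ABP method}, J. Eur. Math. Soc. \textbf{18} (2016), 2971--2998.

\bibitem{CI} M. Christ and M. Iliopoulou, \emph{Inequalities of Riesz--Sobolev type for compact connected Abelian groups}, arXiv:1808.08368.

\bibitem{Frank} R. L. Frank, \emph{Rearrangement methods in the work of Elliott Lieb}, arXiv:2207.05153.

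\bibitem{Helgason} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem{Ionescu1} A. D. Ionescu, \emph{An endpoint estimate for the Kunze--Stein phenomenon and related maximal operators}, Ann. of Math. \textbf{152} (2000), 259--275.

\bibitem{Ionescu2} A. D. Ionescu, \emph{Rearrangement inequalities on semisimple Lie groups}, Math. Ann. \textbf{332} (2005), 739--758.

\bibitem{IV} P. Ivanisvili and A. Volberg, \emph{Bellman partial differential equation and the hill property for classical isoperimetric problems}, arXiv:1506.03409.

\bibitem{deJeu} M. F. E. de Jeu, \emph{The Dunkl transform}, Invent. Math. \textbf{113} (1993), 147--162.

\bibitem{Kingman} J. F. C. Kingman, \emph{Random walks with spherical symmetry}, Acta Math. \textbf{109} (1963), 11--53.

\bibitem{MN} E. Mossel and J. Neeman, \emph{Robust optimality of Gaussian noise stability}, J. Eur. Math. Soc. \textbf{17} (2015), 433--482.

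\bibitem{Riesz} F. Riesz, \emph{Sur une in\'egalit\'e int\'egrale}, J. London Math. Soc. \textbf{5} (1930), 162--168.

\bibitem{Rosler1} M. R\"osler, \emph{Positivity of Dunkl's intertwining operator}, Duke Math. J. \textbf{98} (1999), 445--463.

\bibitem{Rosler2} M. R\"osler, \emph{A positive radial product formula for the Dunkl kernel}, Trans. Amer. Math. Soc. \textbf{355} (2003), 2413--2438.

\bibitem{Rosler3} M. R\"osler, \emph{Dunkl operators: theory and applications}, Lecture Notes in Math. \textbf{1817}, Springer, 2003, 93--135.

\bibitem{Sobolev} S. L. Sobolev, \emph{On a theorem of functional analysis}, Mat. Sb. (N.S.) \textbf{4} (1938), 471--497.

\bibitem{Velicu} A. Velicu, \emph{Sobolev-type inequalities for Dunkl operators}, J. Funct. Anal. \textbf{279} (2020), 108695.

\bibitem{WM} L. Wang and M. Madiman, \emph{Beyond the entropy power inequality, via rearrangements}, IEEE Trans. Inform. Theory \textbf{60} (2014), 5116--5137.

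\end{thebibliography}

\end{document}
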